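\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cost}{\operatorname{cost}}

\title{A logarithmic approximation for stochastic scheduling on identical machines with arbitrary distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}\\
We study the non-preemptive scheduling of $n$ jobs with independent random processing times on $m$ identical machines, with the aim of minimizing the expected total weighted completion time. For arbitrary distributions, earlier guarantees grow linearly with the largest squared coefficient of variation $\Delta$, or polynomially with $m$ or $n$. We compute in polynomial time a fixed list of the jobs whose cost is within a factor $O(\log(2+\min\{\Delta,n/m\}))$ of the best adaptive policy. We split the time axis into sub-intervals and bound the optimal policy on each of them by a dual multiplier and an index rule. A new tail inequality for truncated sums turns these lower bounds into one list, without using additional machines. A family of two-machine instances shows that the logarithmic dependence on $n$ and on $\Delta$ is optimal for fixed lists.

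\section{Introduction}

The problem $P\,\|\,\E[\sum w_jC_j]$ is a basic model of scheduling under uncertainty. The processing times of the jobs are independent with known distributions, and a job cannot be interrupted once it has started. A policy may adapt to everything it has observed so far \cite{MRW84}. On one machine it is optimal to order the jobs by the ratio of weight to expected processing time \cite{Rot66}; this is the WSEPT rule. On identical parallel machines, M\"ohring, Schulz and Uetz \cite{MSU99} proved that WSEPT is an $O(1+\Delta)$-approximation, where $\Delta$ bounds the squared coefficients of variation. Later work improved the constants \cite{JS18} and treated online arrivals \cite{MUV06} and unrelated machines \cite{SSU16}. All these guarantees are linear in $\Delta$. Eberle et al.\ \cite{EFMM19} showed that index policies, which give each job a priority from its own data alone, lose a factor $\Omega(\Delta^{1/4})$.

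A second line of work seeks guarantees that do not depend on the distributions, and concerns unit weights. Im, Moseley and Pruhs \cite{IMP15} obtained the ratio $O(\log^2n+m\log n)$. Subsequent progress has been made for Bernoulli jobs, which take only one value other than zero. For such jobs, Gupta, Moseley and Zhou \cite{GMZ23} reached the ratio $\sqrt m\,(\log n)^{O(1)}$, Antoniadis et al.\ \cite{AHSU25} reached $O(\log n)$ in quasi-polynomial time, and Hwang \cite{Hwa26} recently gave a quasi-polynomial-time approximation scheme. Moseley et al.\ \cite{MPUZ26} proved that the exact problem is \#P-hard.

For arbitrary distributions it has remained open whether the polynomial losses in $\Delta$ and in $m$ can be avoided. We know of no earlier guarantee that is polylogarithmic in $n$ or sublinear in $\Delta$, even for unit weights. There are three obstacles.
\begin{itemize}
\item The benchmark is adaptive, and the classical lower bound from expected processing times may be far from its cost.
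\item A job delays others both by adding work and by blocking a machine for a long time. The jobs that do most harm change with the time scale.
\item The probability that all machines are blocked can be exponentially sensitive to $m$. An analysis therefore cannot give up a constant fraction of the machines.
\end{itemize}

Our lower bounds bear a resemblance to the split-and-dual method that Mei, Liu and Chen \cite{MLC21} developed for robust second-order stochastic dominance constraints. They must control expected shortfalls $\E(\eta-X)_+$ for a continuum of thresholds $\eta$. They split the range of $\eta$, exchange optimization and integration on each piece, and give each piece its own dual multiplier. In our problem the threshold is a time $t$, and the work that a job can bring before $t$ is $\min\{X,t\}=t-(t-X)_+$. We split the time axis, let the benchmark optimize separately on every piece, and dualize the capacity constraint of that piece. A second relaxation on each piece accounts for blocked machines. The solutions of the pieces must then be merged into one schedule.

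The merging step uses an idea from \cite{IMP15,GMZ23}: form batches of geometrically decreasing size, and postpone the jobs that are most likely to be long at each scale. What allows us to remove the polynomial loss in $m$ is the combination of the dual bound with a new probabilistic inequality. Our contributions are as follows.
\begin{itemize}
\item We give a deterministic polynomial-time $O(\log(2+\min\{\Delta,n/m\}))$-approximation for arbitrary weights and distributions (Theorem \ref{thm:main}). It extends to release dates.
\item We bound the expected waiting time behind any set of independent jobs by a mean-load term and a blocking term, with absolute constants (Theorem \ref{thm:wait}).
\item We determine the worst-case ratio between the best static list and the best adaptive policy. It is $\Theta(\log n)$ as a function of $n$, and $\Theta(\log\Delta)$ as a function of large $\Delta$ (Theorems \ref{thm:main} and \ref{thm:gap}).
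\end{itemize}
Hwang \cite[Theorem 7.1]{Hwa26} has already shown that an approximation scheme for Bernoulli jobs must be adaptive. We claim no priority for separating static from adaptive policies, and include Theorem \ref{thm:gap} to certify that our upper bound is tight. We do not obtain a constant-factor approximation, and we have not optimized the constants.

Section \ref{sec:pre} fixes the model. Section \ref{sec:low} derives the lower bounds on the optimal policy. Section \ref{sec:up} constructs and analyzes the list. Section \ref{sec:gap} presents the tight instances, and Section \ref{sec:end} concludes.

\section{Preliminaries}\label{sec:pre}

\subsection{Stochastic scheduling and static lists}

Let $J=\{1,\dots,n\}$. Job $j$ has a weight $w_j>0$ and a processing time $X_j\ge0$ with mean $e_j$. The $X_j$ are independent. We put $\Delta=\max_j\Var(X_j)/e_j^2$, which may be infinite, and write $w(A)=\sum_{j\in A}w_j$ and $e(A)=\sum_{j\in A}e_j$. Let $\D=\{2^k:k\in\mathbb Z\}$. We shall often use
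\begin{equation}\label{eq:geo}
\sum_{t\in\D,\ t\le x}t\le 2x\qquad(x\ge0).
\end{equation}

A policy starts the jobs one after another, possibly at the same instant, each on an idle machine. Job $j$ starts at $S_j$ and completes at $C_j=S_j+X_j$. Policies are non-anticipative. The only consequence we need is that the identity and start time of the next job are functions of the processing times of the jobs started earlier and of independent internal randomness. In particular, $S_j$ is independent of $X_j$. The problem is
\[
\OPT=\inf_{\Pi}\ \cost(\Pi),\qquad \cost(\Pi)=\sum_{j\in J}w_j\E C_j .
\]
Clearly $\OPT\ge\sum_jw_je_j$.

\begin{definition}
A \emph{static list policy} fixes an order of $J$ in advance and starts the jobs in this order, each as early as possible.
\end{definition}

\begin{assumption}\label{ass:basic}
We have $m\ge2$ and $0<e_j<\infty$ for all $j$. The jobs are numbered so that $w_1/e_1\ge\dots\ge w_n/e_n$.
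\end{assumption}

This loses nothing when $\OPT$ is finite: WSEPT is optimal for $m=1$ \cite{Rot66}, and jobs with $e_j=0$ can be put first. Throughout, $\Gamma$ is the least power of two with
\[
\Gamma\ge 2+\min\{\Delta,n/m\},\qquad\text{and}\qquad \gamma=\log_2\Gamma\ge1 .
\]

\subsection{The mean-value bound}

Define
\[
\lambda_j=\frac1m\sum_{i\le j}e_i,\qquad U=\sum_{j\in J}w_j\lambda_j .
\]
The quantity $U$ is a crude estimate of $\OPT$. We use it only to locate the time scales that matter. The bound in terms of $\Delta$ below is due to \cite{MSU99}.

\begin{lemma}\label{lem:U}
$U\le\min\{n/m,\ 1+\Delta/2\}\cdot\OPT\le\Gamma\cdot\OPT$.
\end{lemma}

\begin{proof}
For $i\le j$ we have $w_je_i\le w_ie_j$, so $w_je_i\le\sqrt{w_ie_i\,w_je_j}\le(w_ie_i+w_je_j)/2$. Summing over $i\le j$ gives $mU\le\frac{n+1}{2}\sum_jw_je_j\le n\,\OPT$.

Now let $\Delta<\infty$, fix a policy, and let $A=\{1,\dots,k\}$. At most $m$ jobs run at any time, so
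\[
\sum_{j\in A}X_j\Big(S_j+\frac{X_j}2\Big)=\sum_{j\in A}\int_{S_j}^{C_j}s\,ds\ge\frac1{2m}\Big(\sum_{j\in A}X_j\Big)^2 .
\]
Take expectations, use Jensen's inequality on the right, and add $\frac12\sum_Ae_j^2\ge\frac1{2m}\sum_Ae_j^2$. This yields
\[
\sum_{j\le k}e_j\big(\E S_j+(1+\Delta/2)e_j\big)\ge\frac1{2m}\Big(e(A)^2+\sum_{j\le k}e_j^2\Big)=\sum_{j\le k}e_j\lambda_j .
\]
Multiply by $w_k/e_k-w_{k+1}/e_{k+1}\ge0$, where $w_{n+1}/e_{n+1}:=0$, and sum over $k$. We obtain $U\le\cost(\Pi)+\frac\Delta2\sum_jw_je_j\le(1+\Delta/2)\cost(\Pi)$.
\end{proof}

\subsection{Outline of the lower and upper bounds}

The argument has three steps.

1) For each $t\in\D$ we solve a volume sub-problem and a blocking sub-problem. Each tells us which jobs to postpone beyond time $t$. Propositions \ref{prop:vol} and \ref{prop:block} charge the postponed weight to $\OPT$.

2) Theorem \ref{thm:wait} shows that volume and blocking together control the waiting time behind a set of jobs, in whatever order that set is listed.

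3) For each weight budget, only $2\gamma$ sub-intervals matter. Algorithm \ref{alg:list} shares the budget among them, and Theorem \ref{thm:main} adds up the costs.

\section{Lower bound approximation of the optimal policy}\label{sec:low}

For a policy $\Pi$, let $u(t)=\sum_jw_j\Prob(C_j>t)$. This function is non-increasing and $\cost(\Pi)=\int_0^\infty u(t)\,dt$. Splitting the time axis into the intervals $(t/2,t]$, $t\in\D$, gives
\begin{equation}\label{eq:split}
\sum_{t\in\D}t\,u(t)\le2\cost(\Pi).
\end{equation}
We now relax the problem separately for each $t$.

\subsection{The volume sub-problem and its dual}

Fix $t>0$ and let $z_j=z_j(t)=\E\min\{X_j/t,1\}\in(0,1]$. Consider the cheapest way to remove fractions of jobs so that the expected truncated work fits on the machines:
\begin{equation}\label{eq:LP}
\min_{y\in[0,1]^J}\Big\{\sum_jw_jy_j\ :\ \sum_j(1-y_j)z_j\le m\Big\}.
\end{equation}
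Order the jobs by non-decreasing $w_j/z_j$. Let $D_t$ be the shortest initial segment of this order such that
\begin{equation}\label{eq:D}
\sum_{j\notin D_t}z_j(t)\le m+1 .
\end{equation}

\begin{lemma}\label{lem:dual}
Every feasible solution $y$ of \eqref{eq:LP} satisfies $w(D_t)\le\sum_jw_jy_j$.
\end{lemma}

\begin{proof}
We may assume $D_t\neq\emptyset$. Minimality and $z_j\le1$ give $\sum_{j\notin D_t}z_j>m$, and hence $\sum_jy_jz_j\ge\sum_{j\in D_t}z_j$. As dual multiplier $\beta$ take the ratio $w_j/z_j$ of the last job of $D_t$. Then $w_j\le\beta z_j$ on $D_t$ and $w_j\ge\beta z_j$ outside $D_t$. Therefore
\[
\sum_jw_jy_j-w(D_t)=\sum_{j\notin D_t}w_jy_j-\sum_{j\in D_t}w_j(1-y_j)\ge\beta\Big(\sum_jy_jz_j-\sum_{j\in D_t}z_j\Big)\ge0. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:vol}
$\sum_{t\in\D}t\,w(D_t)\le(10+\gamma)\,\OPT$.
\end{proposition}

\begin{proof}
Fix a policy and $t\in\D$. During $[0,t]$, job $j$ occupies a machine for the time
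\[
\min\{X_j,(t-S_j)_+\}\ge(1-S_j/t)_+\min\{X_j,t\}.
\]
These times add up to at most $mt$. Since $S_j$ and $X_j$ are independent,
\begin{equation}\label{eq:cap}
\sum_j z_j\,\E(1-S_j/t)_+\le m .
\end{equation}
This already gives a feasible solution of \eqref{eq:LP}, but it charges each job at infinitely many scales. We remove the charges with $S_j\le t/\Gamma$ and then restore feasibility.

Let $x_j=\E\big[\min\{S_j/t,1\}\,\one\{S_j>t/\Gamma\}\big]$. Considering the cases $S_j\le t/\Gamma$ and $S_j>t/\Gamma$ shows that $\E(1-S_j/t)_+\ge(1-1/\Gamma)(1-x_j)$. Thus \eqref{eq:cap} gives
\[
\sum_j(1-x_j)z_j\le\frac{m}{1-1/\Gamma}.
\]
Let $Q=\{j:\lambda_j>t/2\}$. The set $J\setminus Q$ is an initial segment of $1,\dots,n$ with $e(J\setminus Q)\le mt/2$, so $\sum_{j\notin Q}z_j\le m/2$. Define $y\in[0,1]^J$ by $1-y_j=(1-2/\Gamma)(1-x_j)$ for $j\in Q$, and $y_j=x_j$ otherwise. Using $0\le1-2/\Gamma\le(1-1/\Gamma)^2$, we get
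\[
\sum_j(1-y_j)z_j\le\Big(1-\frac2\Gamma\Big)\sum_j(1-x_j)z_j+\frac2\Gamma\sum_{j\notin Q}z_j\le\Big(1-\frac1\Gamma\Big)m+\frac m\Gamma=m .
\]
So $y$ is feasible. As $y_j\le x_j+\frac2\Gamma\one\{j\in Q\}$, Lemma \ref{lem:dual} yields
\[
t\,w(D_t)\le\sum_jw_j\E\big[\min\{S_j,t\}\one\{t<\Gamma S_j\}\big]+\frac2\Gamma\sum_jw_j\,t\,\one\{t<2\lambda_j\}.
\]
Sum over $t\in\D$. In the first term, the values $t\le S_j$ contribute at most $2S_j$ by \eqref{eq:geo}, and there are at most $\gamma$ values in $(S_j,\Gamma S_j)$. The second term sums to at most $8U/\Gamma$. The total is at most $(2+\gamma)\cost(\Pi)+8U/\Gamma$. Take the infimum over $\Pi$ and apply Lemma \ref{lem:U}.
\end{proof}

\subsection{The blocking sub-problem}

Fix $t>0$. Call job $j$ \emph{long} if $X_j>t$, and let $q_j=\Prob(X_j>t)$. Let $\sigma_t$ be an order of $J$ by non-increasing $w_j(1-q_j)/q_j$, with the jobs having $q_j=0$ first. Let $L_t$ be the weight of the final segment of $\sigma_t$ that begins with the $m$th long job. If there are fewer than $m$ long jobs, set $L_t=0$.

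For $r\ge0$, let $B_t(r)$ be the longest final segment of $\sigma_t$ of weight at most $r$. By maximality,
\begin{equation}\label{eq:B}
\text{if $J\setminus B_t(r)$ contains at least $m$ long jobs, then $L_t>r$.}
\end{equation}
The next proof uses the classical interchange argument for quiz problems; see, e.g., \cite{Kad69}.

\begin{proposition}\label{prop:block}
Every policy satisfies $\E L_t\le u(t)$ for all $t>0$. Consequently, $\sum_{t\in\D}t\,\E L_t\le2\,\OPT$.
\end{proposition}

\begin{proof}
Consider the following game. A player inspects the jobs one at a time, in an adaptive order, and learns each processing time on inspection. She collects $w_j$ if $j$ is not long and fewer than $m$ long jobs were inspected before $j$.

We first show that $\sigma_t$ maximizes her expected gain among fixed orders. Exchanging two adjacent jobs $i,j$ affects the gain only if exactly $m-1$ long jobs precede them. Given this event, the expected gain with $i$ first exceeds that with $j$ first by
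\[
q_jw_i(1-q_i)-q_iw_j(1-q_j),
\]
which is non-negative if $i$ precedes $j$ in $\sigma_t$. So $\sigma_t$ is a best fixed order, and it does not depend on $m$.

It is also optimal among adaptive strategies. We use induction on the number of jobs, for all $m\ge0$ simultaneously; the case $m=0$ is trivial. After the first inspection, the remaining jobs still have their original distributions, and the parameter is $m$ or $m-1$. By induction, the restriction of $\sigma_t$ is an optimal continuation in both cases. Hence some fixed order is optimal, and so is $\sigma_t$.

A scheduling policy defines a strategy by inspecting the jobs in the order in which it starts them. Suppose $C_j\le t$. Then $j$ is not long. Moreover, every long job started before $j$ is still running at time $S_j\le t$, so there are fewer than $m$ of them. Thus $w_j$ is collected. It follows that $u(t)$ is at least the expected weight that $\sigma_t$ fails to collect. None of the jobs counted in $L_t$ is collected by $\sigma_t$, so $\E L_t\le u(t)$. The second claim follows from \eqref{eq:split}.
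\end{proof}

\section{Upper bound approximation by a static list}\label{sec:up}

For $A\subseteq J$ and $t>0$, define
\[
Z_A(t)=\sum_{j\in A}\min\{X_j/t,1\},\qquad N_A(t)=\sum_{j\in A}\one\{X_j>t\},
\]
\[
H_A(t)=\Prob(Z_A(t)\ge m),\qquad G_A(t)=\Prob(N_A(t)\ge m).
\]
All four are non-increasing in $t$. Suppose that all predecessors of job $j$ in a static list belong to $A$. If $S_j\ge t$, these predecessors keep all machines busy during $[0,t)$, and so $Z_A(t)\ge m$. Therefore
\begin{equation}\label{eq:wait}
\E S_j\le\int_0^\infty H_A(t)\,dt .
\end{equation}

\subsection{Quantitative analysis of the waiting time}

Section \ref{sec:low} gives us control of $\E Z_A$ and of $G_A$. We show that these two quantities control $H_A$, at the same level $m$. The first lemma is a form of the zero-bias identity of Goldstein and Reinert \cite{GR97}.

\begin{lemma}\label{lem:cov}
Let $Y$ be a finite sum of independent random variables with values in $[0,1]$. For every real $k$,
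\[
\Var(Y)\,\Prob(Y\ge k+1)\le\E\big[(Y-\E Y)(Y-k)_+\big]\le\Var(Y)\,\Prob(Y\ge k-1).
\]
\end{lemma}

\begin{proof}
Write $Y=\sum_j\xi_j$, $Y_j=Y-\xi_j$ and $f(y)=(y-k)_+$. Let $\xi_j'$ be an independent copy of $\xi_j$. The middle expression equals
\[
\sum_j\tfrac12\E\big[(\xi_j-\xi_j')\big(f(Y_j+\xi_j)-f(Y_j+\xi_j')\big)\big].
\]
On $[Y_j,Y_j+1]$, the difference quotients of $f$ lie between $\one\{Y_j\ge k\}$ and $\one\{Y_j\ge k-1\}$. By independence, the $j$th term lies between $\Var(\xi_j)\Prob(Y_j\ge k)$ and $\Var(\xi_j)\Prob(Y_j\ge k-1)$. Now use $Y-1\le Y_j\le Y$.
\end{proof}

We also need a standard fact. If $N$ is a sum of independent $\{0,1\}$-valued variables, then $p(i)=\Prob(N\ge i)$ is log-concave in $i\in\mathbb Z$, because convolution preserves log-concavity \cite{KG71}. In particular, for each integer $g\ge1$, the ratio $p(i+g)/p(i)$ is non-increasing on $\{i:p(i)>0\}$.

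\begin{proposition}\label{prop:rec}
If $\E Z_A(t)\le m+1$, then
\[
H_A(256t)\le2G_A(t)+\frac1{512}H_A(t).
\]
\end{proposition}

\begin{proof}
Write $N=N_A(t)$ and $G=G_A(t)$. We may assume $G<1/2$. Put
\[
V=Z_A(t)-N=\sum_{j\in A}\frac{X_j}{t}\one\{X_j\le t\},\qquad Y=N+\frac V2,\qquad a=m+1-\E N .
\]
Then $Y\le Z_A(t)$, and $Y$ is a sum of independent $[0,1]$-valued variables. The hypothesis gives $0\le\E V\le a$, so
\begin{equation}\label{eq:meanY}
\E Y\le m+1-a/2 .
\end{equation}
Let $g$ be the least positive integer with $\Prob(N\ge m-g)>2G$. It exists because $\Prob(N\ge0)=1$, and it satisfies $\Prob(N>m-g)\le2G$.

\emph{Step 1: reduction to an overshoot of $Y$.} Comparing terms job by job, we have $Z_A(256t)\le N+V/256$. If $Z_A(256t)\ge m$ and $N\le m-g$, then $V\ge256(m-N)$, and hence $Y\ge m+127(m-N)\ge m+127g$. Thus
\begin{equation}\label{eq:over}
H_A(256t)\le2G+\Prob(Y\ge m+127g).
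\end{equation}

\emph{Step 2: the variance of $Y$.} Let $k=m-g-1$, and let $R$ have the law of $N-k$ conditioned on $N\ge m-g$. Since $\Prob(N\ge m)<\frac12\Prob(N\ge m-g)$, log-concavity gives
\[
\Prob(R>ig)=\frac{\Prob(N\ge m-g+ig)}{\Prob(N\ge m-g)}\le2^{-i},\qquad i=0,1,2,\dots
\]
So $R/g$ is stochastically dominated by a geometric variable on $\{1,2,\dots\}$ with parameter $1/2$. Hence $\E R\le2g$ and $\E R^2\le6g^2$. As $k-\E N\le a$, the left inequality of Lemma \ref{lem:cov}, applied to $N$, yields
\[
\Var(N)\le\E[(R+a)R]\le6g^2+2ag .
\]
The contributions of one job to $N$ and to $V$ lie in $[0,1]$ and have product zero. Their covariance is therefore non-positive, and $\Var(V)\le\E V\le a$. It follows that
\begin{equation}\label{eq:varY}
\Var(Y)\le\Var(N)+a/4\le6g^2+3ag .
\end{equation}

\emph{Step 3: decay of the tail of $Y$.} Let $y\ge m$. By \eqref{eq:meanY}, the variable $(Y-\E Y)(Y-y-1)_+$ is non-negative, and it is at least $(15g+a/2)\cdot15g$ when $Y\ge y+16g$. The right inequality of Lemma \ref{lem:cov} and \eqref{eq:varY} give
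\[
\Prob(Y\ge y+16g)\le\frac{6g^2+3ag}{225g^2+\frac{15}2ag}\,\Prob(Y\ge y)\le\frac25\,\Prob(Y\ge y).
\]
Applying this seven times, starting from $y=m$, we find
\[
\Prob(Y\ge m+112g)\le(2/5)^7\,\Prob(Y\ge m)\le H_A(t)/512 .
\]
Together with \eqref{eq:over}, this proves the claim.
\end{proof}

\begin{theorem}\label{thm:wait}
If $\tau>0$ and $\sum_{j\in A}\E\min\{X_j,\tau\}\le(m+1)\tau$, then
\[
\int_0^\infty H_A(t)\,dt\le512\,\tau+1024\int_0^\infty G_A(t)\,dt .
\]
\end{theorem}

\begin{proof}
Denote the left side by $I$. It is finite, because $H_A(t)\le\Prob(\sum_{j\in A}X_j\ge mt)$. Proposition \ref{prop:rec} applies to every $t\ge\tau$, so
\[
I\le256\tau+256\int_\tau^\infty H_A(256t)\,dt\le256\tau+512\int_0^\infty G_A(t)\,dt+\frac I2. \qedhere
\]
\end{proof}

\subsection{Construction of the list}

We build the list from its end. For each budget $\rho\in\D$, we choose a set $R_\rho$ of weight $O(\rho)$ to be postponed. One part of it reduces the total mean, one part reduces the truncated volume, and the rest is shared by the blocking sub-problems at the relevant scales.

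\begin{algorithm}[ht]
\caption{Static list}\label{alg:list}
\begin{algorithmic}
\STATE Let $\rho_0$ be the largest element of $\D$ with $\rho_0<\min_jw_j$, and let $\rho_1$ be the least element of $\D$ with $\rho_1\ge w(J)$. Set $R_{\rho_1}=J$.
\FOR{$\rho\in\D$ with $\rho_0\le\rho<\rho_1$}
\STATE Let $M_\rho$ be the longest final segment of $1,\dots,n$ of weight at most $\rho$.
\STATE Let $t_\rho$ be the least element of $\D$ with $t_\rho\ge e(J\setminus M_\rho)/m$.
\STATE Let $T_\rho=\{t\in\D:\ t_\rho/\Gamma\le t<\Gamma t_\rho\}$.
\STATE Let $\tau_\rho$ be the least $t\in T_\rho$ with $w(D_t)\le\rho$.
\STATE Set $R_\rho=M_\rho\cup D_{\tau_\rho}\cup\bigcup_{t\in T_\rho}B_t\big(\rho/(2\gamma)\big)$.
\ENDFOR
\STATE Define the \emph{level} of job $j$ as the least $\rho$ with $j\in R_\rho$.
\STATE Output the jobs in order of non-increasing level, breaking ties arbitrarily.
\end{algorithmic}
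\end{algorithm}

From now on, sums over $\rho$ run over $\rho\in\D$ with $\rho_0\le\rho<\rho_1$.

\begin{lemma}\label{lem:alg}
Algorithm \ref{alg:list} is well defined. We have $R_{\rho_0}=\emptyset$, $w(R_\rho)\le3\rho$ for $\rho_0\le\rho\le\rho_1$, and
\begin{equation}\label{eq:trho}
\sum_\rho\rho\,t_\rho\le4U\le4\Gamma\cdot\OPT .
\end{equation}
\end{lemma}

\begin{proof}
For $\rho<\rho_1$ we have $\rho<w(J)$, so $M_\rho\ne J$ and $t_\rho$ exists. For $t=t_\rho\in T_\rho$, the indicator vector of $M_\rho$ is feasible in \eqref{eq:LP}, because $z_j(t)\le e_j/t$. Lemma \ref{lem:dual} gives $w(D_{t_\rho})\le\rho$, so $\tau_\rho$ exists.

Since $|T_\rho|=2\gamma$, we have $w(R_\rho)\le3\rho$. For $\rho=\rho_0$, every set in the union has weight less than $\min_jw_j$ and is therefore empty.

Finally, $i\notin M_\rho$ exactly when $\rho<\sum_{j\ge i}w_j$. By \eqref{eq:geo},
\[
\sum_\rho\rho\,t_\rho\le\frac2m\sum_ie_i\sum_{\rho:\ i\notin M_\rho}\rho\le\frac4m\sum_ie_i\sum_{j\ge i}w_j=4U .
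\]
Lemma \ref{lem:U} completes the proof.
\end{proof}

\subsection{The performance guarantee}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:basic}, the static list policy given by Algorithm \ref{alg:list} has cost at most
\[
3\cdot10^5\,\gamma\cdot\OPT=O\big(\log(2+\min\{\Delta,n/m\})\big)\cdot\OPT .
\]
For rational weights and explicitly given finite rational distributions, the algorithm runs in polynomial time.
\end{theorem}

\begin{proof}
Let $A_\rho=J\setminus R_\rho$. Every level has the form $2\rho$ with $\rho_0\le\rho<\rho_1$. The jobs of level $2\rho$ have total weight at most $6\rho$. These jobs and all their predecessors have level at least $2\rho$, so they belong to $A_\rho$. Since $A_\rho\subseteq J\setminus D_{\tau_\rho}$, inequality \eqref{eq:D} lets us apply Theorem \ref{thm:wait} with $\tau=\tau_\rho$. With \eqref{eq:wait}, this gives
\begin{equation}\label{eq:master}
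\sum_jw_j\E S_j\le3072\Big(\sum_\rho\rho\,\tau_\rho+2\sum_\rho\rho\int_0^\infty G_{A_\rho}(s)\,ds\Big).
\end{equation}

\emph{The volume term.} Either $\tau_\rho=t_\rho/\Gamma$, or $\tau_\rho=2t$ for some $t\in\D$ with $w(D_t)>\rho$. By \eqref{eq:trho}, \eqref{eq:geo} and Proposition \ref{prop:vol},
\begin{equation}\label{eq:volsum}
\sum_\rho\rho\,\tau_\rho\le4\,\OPT+\sum_{t\in\D}2t\sum_{\rho<w(D_t)}\rho\le4\,\OPT+4\sum_{t\in\D}t\,w(D_t)\le(44+4\gamma)\,\OPT .
\end{equation}

\emph{The blocking term.} Fix $\rho$ and divide the integral into three ranges. The range $s<t_\rho/\Gamma$ contributes at most $t_\rho/\Gamma$.

For $s\ge\Gamma t_\rho$, write $N=N_{A_\rho}(s)$. Since $A_\rho\subseteq J\setminus M_\rho$, Markov's inequality gives $\E N\le mt_\rho/s$. By independence and $m\ge2$,
\[
G_{A_\rho}(s)\le\frac{\E[N(N-1)]}{m(m-1)}\le\frac{(\E N)^2}{m(m-1)}\le\frac{2t_\rho^2}{s^2}.
\]
This range contributes at most $2t_\rho/\Gamma$.

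The remaining range is the union of the intervals $[t,2t)$ with $t\in T_\rho$. On such an interval, \eqref{eq:B} gives $G_{A_\rho}(s)\le G_{A_\rho}(t)\le\Prob(2\gamma L_t>\rho)$. Now sum over $\rho$ and use \eqref{eq:trho}, \eqref{eq:geo} and Proposition \ref{prop:block}:
\begin{align}
\sum_\rho\rho\int_0^\infty G_{A_\rho}(s)\,ds
&\le\frac3\Gamma\sum_\rho\rho\,t_\rho+\sum_{t\in\D}t\,\E\Big[\sum_{\rho<2\gamma L_t}\rho\Big]\nonumber\\
&\le12\,\OPT+4\gamma\sum_{t\in\D}t\,\E L_t\le(12+8\gamma)\,\OPT .\label{eq:blocksum}
\end{align}

Substitute \eqref{eq:volsum} and \eqref{eq:blocksum} into \eqref{eq:master}, and add $\sum_jw_je_j\le\OPT$. The cost is at most $\big(1+3072(68+20\gamma)\big)\OPT\le3\cdot10^5\gamma\,\OPT$.

The algorithm considers $O(1+\log(w(J)/\min_jw_j))$ budgets. For each budget it evaluates $\Prob(X_j>t)$ and $\E\min\{X_j,t\}$ at $2\gamma$ powers of two of polynomial bit length, and it sorts the jobs $O(\gamma)$ times. The running time is thus polynomial.
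\end{proof}

\begin{corollary}
Under Assumption \ref{ass:basic}, the guarantee $O(\log(2+\min\{\Delta,n/m\}))$ is also achieved in polynomial time when each job $j$ has a given release date $r_j\ge0$.
\end{corollary}

\begin{proof}
Order the jobs by non-decreasing release date, and add to $R_\rho$ the longest final segment of weight at most $\rho$. Then $w(R_\rho)\le4\rho$. Let $r(\rho)$ be the largest release date in $A_\rho$, or $0$ if this set is empty. If $r(\rho)>s$, then the jobs with $r_j>s$ weigh more than $\rho$. Integrating over $s$ and using \eqref{eq:geo} gives $\sum_\rho\rho\,r(\rho)\le2\sum_jw_jr_j$.

For a job $j$ of level $2\rho$, its predecessors keep all machines busy during $[r(\rho),S_j)$. So \eqref{eq:wait} holds with the additional term $r(\rho)$, and the rest of the proof of Theorem \ref{thm:main} applies. Finally, the optimum with release dates is at least $\max\{\OPT,\sum_jw_jr_j\}$.
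\end{proof}

\section{Case study: the price of a static list}\label{sec:gap}

A static list has to share its last positions among all time scales. An adaptive policy can first find out which scale is causing trouble. The following instances show that this difference is worth a logarithmic factor.

\begin{theorem}\label{thm:gap}
For every integer $K\ge1$ there is an instance with two machines, unit weights, $n=K4^K$ and $\Delta<K16^K$, on which every static list policy costs at least $\frac K{2048}\OPT$.
\end{theorem}

\begin{proof}
Let $b=4^K$. For $k=1,\dots,K$, put $\mu_k=4^{-k}/K$ and $s_k=\mu_k^{-2}$. Group $k$ consists of $b$ jobs. Each has processing time $s_k$ with probability $p_k=\mu_k/b$, and $0$ otherwise. Then $\Delta<1/p_K=K16^K$, and
\begin{equation}\label{eq:pair}
\mu_i\mu_k\min\{s_i,s_k\}=4^{-|i-k|}.
\end{equation}

\emph{Static lists.} Fix a list. Call the $(b/2)$th job of group $k$ in this list the midpoint of the group, and let $h_k$ be the number of jobs after it. The $i$th midpoint from the end is followed by the second halves of $i$ groups. Hence $\sum_kh_k\ge bK^2/4$.

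At least two of the first $b/2$ jobs of group $k$ are nonzero with probability at least
\[
\binom{b/2}2p_k^2(1-p_k)^{b/2}\ge\frac{\mu_k^2}{32}.
\]
In that event, no job after the midpoint starts before time $s_k$. The intervals $(s_k/2,s_k]$ are disjoint, so
\[
\sum_j\E S_j\ge\sum_k\frac{s_k}2\sum_j\Prob(S_j\ge s_k)\ge\sum_k\frac{s_k}2\cdot\frac{\mu_k^2}{32}\,h_k\ge\frac{bK^2}{256}.
\]

\emph{An adaptive policy.} Run the jobs in any order on the first machine. If all of them are zero, they all finish at time $0$. Otherwise, the first nonzero job $j^*$ is still running at time $1$. Let $k$ be its group. From time $1$ on, list-schedule the remaining jobs on both machines, taking the groups $i$ in order of non-increasing $|i-k|$.

The probability that $j^*$ exists and lies in group $k$ is at most $\mu_k$. Given $j^*$, the remaining jobs have their original distributions. For a remaining job $j$, both machines are busy during $[1,S_j)$, including the one that does not process the longest earlier job. Therefore
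\[
S_j\le1+\sum\min\{X_{j'},X_{j''}\},
\]
where the sum is over all unordered pairs of distinct jobs started before $j$.

A remaining job of group $i$ precedes at most $(2|i-k|+1)b$ jobs. By \eqref{eq:pair}, the pairs that contain $j^*$ contribute to $\sum_j\E S_j$ at most
\[
b\sum_{k,i}(2|i-k|+1)4^{-|i-k|}\le4Kb .
\]
The other pairs contribute at most
\[
n\Big(\sum_k\mu_k\Big)\sum_{i,i'}4^{-|i-i'|}\le Kb\cdot\frac1{3K}\cdot\frac{5K}3\le Kb .
\]
The initial wait contributes at most $n=Kb$, and $\sum_je_j=\sum_kK4^k\le2Kb$. Thus $\OPT\le8Kb$, and the ratio is at least $K/2048$.
\end{proof}

In these instances $K=\Theta(\log n)=\Theta(\log\Delta)$. Hence no static list policy improves the order of the guarantee in Theorem \ref{thm:main} as a function of $n$ or of $\Delta$, however much time is spent on computing the list.

\section{Conclusion}\label{sec:end}

We have given a polynomial-time approximation for $P\,\|\,\E[\sum w_jC_j]$ whose ratio is logarithmic both in the number of jobs per machine and in the variability parameter $\Delta$. It applies to arbitrary independent processing times and arbitrary weights. The lower bounds come from splitting the time axis and solving a volume problem and a blocking problem on each piece. Theorem \ref{thm:wait} shows that these two effects account for the waiting time up to an absolute constant.

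Whether a constant factor can be achieved in polynomial time remains open. By Theorem \ref{thm:gap}, it cannot be achieved by a static list policy. Extending the logarithmic guarantee to machines of different speeds, or to precedence constraints, is another natural question.

\begin{thebibliography}{99}

\bibitem{AHSU25} A.~Antoniadis, R.~Hoeksma, K.~Schewior and M.~Uetz. Stochastic scheduling with Bernoulli-type jobs through policy stratification. In \emph{Proc.\ FOCS}, 2025.

\bibitem{EFMM19} F.~Eberle, F.~Fischer, J.~Matuschke and N.~Megow. On index policies for stochastic minsum scheduling. \emph{Operations Research Letters}, 47, 2019.

\bibitem{GR97} L.~Goldstein and G.~Reinert. Stein's method and the zero bias transformation with application to simple random sampling. \emph{Annals of Applied Probability}, 7, 1997.

\bibitem{GMZ23} A.~Gupta, B.~Moseley and R.~Zhou. Minimizing completion times for stochastic jobs via batched free times. In \emph{Proc.\ SODA}, 2023.

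\bibitem{Hwa26} J.~Hwang. A QPTAS for stochastic scheduling of Bernoulli jobs. arXiv:2610.11481, 2026.

\bibitem{IMP15} S.~Im, B.~Moseley and K.~Pruhs. Stochastic scheduling of heavy-tailed jobs. In \emph{Proc.\ STACS}, 2015.

\bibitem{JS18} S.~J\"ager and M.~Skutella. Generalizing the Kawaguchi--Kyan bound to stochastic parallel machine scheduling. In \emph{Proc.\ STACS}, 2018.

\bibitem{Kad69} J.~B.~Kadane. Quiz show problems. \emph{Journal of Mathematical Analysis and Applications}, 27, 1969.

\bibitem{KG71} J.~Keilson and H.~Gerber. Some results for discrete unimodality. \emph{Journal of the American Statistical Association}, 66, 1971.

\bibitem{MUV06} N.~Megow, M.~Uetz and T.~Vredeveld. Models and algorithms for stochastic online scheduling. \emph{Mathematics of Operations Research}, 31, 2006.

\bibitem{MLC21} Y.~Mei, J.~Liu and Z.~Chen. Distributionally robust second-order stochastic dominance constrained optimization with Wasserstein distance. arXiv preprint, January 2021.

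\bibitem{MRW84} R.~H.~M\"ohring, F.~J.~Radermacher and G.~Weiss. Stochastic scheduling problems I: general strategies. \emph{Zeitschrift f\"ur Operations Research}, 28, 1984.

\bibitem{MSU99} R.~H.~M\"ohring, A.~S.~Schulz and M.~Uetz. Approximation in stochastic scheduling: the power of LP-based priority policies. \emph{Journal of the ACM}, 46, 1999.

\bibitem{MPUZ26} B.~Moseley, K.~Pruhs, M.~Uetz and R.~Zhou. Minimizing completion times of stochastic jobs on parallel machines is hard. arXiv:2601.17425, 2026.

\bibitem{Rot66} M.~H.~Rothkopf. Scheduling with random service times. \emph{Management Science}, 12, 1966.

\bibitem{SSU16} M.~Skutella, M.~Sviridenko and M.~Uetz. Unrelated machine scheduling with stochastic processing times. \emph{Mathematics of Operations Research}, 41, 2016.

\end{thebibliography}
\end{document}
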